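\documentclass[aps]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Chaos and Islands at Low Energy for a Free Particle Coupled to a
Harmonic Oscillator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
De Bi\`evre, Parris and Silvius conjectured that a particle on a ring,
coupled to an oscillator over part of the ring, has at small positive
energy $E$ a phase space made of one integrable region and a chaotic sea
without islands. We prove that this picture is correct asymptotically and
false as an exact statement. For all system parameters and all small $E$,
the Lyapunov exponent is positive outside the integrable region, except on
a fraction $O(E^c)$ of the volume. We also find its leading behavior. On
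the other hand, KAM islands occur for an open dense set of energies below
the critical one. For a residual set of energies, of Hausdorff dimension
at least $3/4$, infinitely many islands accumulate on the whole edge of
the integrable region.
\end{abstract}

\maketitle

\section{Introduction}

Regular and chaotic motions coexist in many Hamiltonian systems, but they
are seldom separated by a smooth boundary. Examples such as the mushroom
billiards \cite{Bun} were designed to have this property. A natural
mechanical candidate was put forward by De Bi\`evre, Parris and Silvius
\cite{DPS}, and was later used to study the quantization of mixed systems
\cite{MP}. A particle moves on a ring of length $2+L$, and the Hamiltonian
in reduced units is
\begin{equation}
H=\tfrac12\left(p^2+\Pi^2+\Phi^2\right)-\alpha\Phi\chi(q),
\qquad \alpha,L>0,
\end{equation}
where $\chi$ is the indicator function of the interaction region
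$[-1,1]$. At energies $0<E<\alpha^2/2$ there is an integrable region,
called Void I, in which the particle never leaves $[-1,1]$. The main
conjecture of \cite{DPS}, based on numerical and analytical evidence, is
that for small $E$ the rest of the energy surface is completely chaotic,
with no KAM structures even next to the Void. To our knowledge it has not
been shown that the model is chaotic on a set of positive volume, nor that
islands exist at arbitrarily small energy.

In this paper we prove both. Let $\lambda$ be the upper Lyapunov exponent
of a trajectory, counted per passage of the particle from one section of
the ring to the other.

\begin{theorem}\label{T1}
For all $\alpha,L,\delta>0$ there are $c,C,E_0>0$ such that, for every
$0<E<E_0$,
\[
\left|\frac{\lambda}{\log(1/E)}-\frac78\right|\le\delta
\]
on the complement of Void I in the energy surface, except on a fraction at
most $CE^c$ of the Liouville volume of that complement.
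\end{theorem}

\begin{theorem}\label{T2}
Let $\alpha,L>0$. For an open dense set of $E\in(0,\alpha^2/2)$ there is
an elliptic periodic orbit outside Void I that is surrounded by KAM tori.
Moreover, there is a residual set of energies, of Hausdorff dimension at
least $3/4$ in every subinterval of $(0,\alpha^2/2)$, at which infinitely
many such orbits accumulate at every point of the edge of Void I in the
oscillator phase plane.
\end{theorem}

The two results have a common origin. At low energy each stay of the
particle in one section of the ring shears the oscillator phase plane very
strongly. The two shears are transverse except on the axis $\Pi=0$. An
orbit that keeps returning close to this axis can be stable. A single
close visit can also undo much of the expansion accumulated earlier. This
obstructs the cone arguments used for transverse linked twist maps
\cite{LTM}, and it is the same difficulty as for the standard map.

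For the standard map at large parameter, Duarte \cite{Duarte} found
infinitely many islands for a residual set of parameters, and De Simoi
\cite{DeSimoi} showed that this set has dimension at least $1/4$.
Positivity of the exponent on a set of positive area was proved only
recently, in a preprint by OpenAI \cite{OAI}, and was made quantitative by
Slijep\v cevi\'c \cite{Sl}. Those theorems concern one smooth map of the
torus. They do not apply here, where the map has infinitely many
discontinuities and unbounded derivatives. We do, however, take our
strategy from \cite{OAI}. In particular we take from it the two main
estimates to be proved (cancellations are rare, and a rapidly expanding
stretch decouples its ends), the comparison of past and future at matched
scales with nested coverings, and the use of hyperbolic geometry. The new
ingredients are a sign obstruction to cancellation, the treatment of the
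singularities, and a block renormalization, in the spirit of multiscale
analysis \cite{FS}, that gives a power law for the exceptional volume. No
result of \cite{OAI,Sl} is assumed.

The paper is organized as follows. Section \ref{geo} introduces the
crossing map, and Sec.\ \ref{islands} proves Theorem \ref{T2}. Section
\ref{exp} studies the expansion of curves. The two main estimates occupy
Secs.\ \ref{cancel} and \ref{decouple}, and they are combined in Sec.\
\ref{chaos} to prove Theorem \ref{T1}. We close with a discussion of what
remains open.

\section{The Dynamics on Two Disks}\label{geo}

We use the geometric description of \cite{DPS}, in rescaled form. Put
$R=\alpha/\sqrt{2E}>1$ and $z=(x,y)=(\Phi,\Pi)/\sqrt{2E}$. Label the
outside of the interaction region by $+$ and the inside by $-$. The point
$z$ turns clockwise at unit rate, about $(0,0)$ or $(R,0)$ respectively.
Define actions and angles by
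\begin{gather}
I_+=\tfrac12(x^2+y^2),\qquad I_-=I_+/R-x,\qquad A^2=R^2+2RI_-,\notag\\
(x,y)=\sqrt{2I_+}\,(\cos\phi_+,-\sin\phi_+)
=\bigl(R-A\cos(\phi_-/R),\,A\sin(\phi_-/R)\bigr).\label{charts}
\end{gather}
The angles have periods $2\pi$ and $2\pi R$, and both charts carry the
area form $\omega=dI_\pm\wedge d\phi_\pm=dy\wedge dx$.

Energy conservation gives $p^2=2E(1-2I_+)$ outside and $p^2=2E(1-2RI_-)$
inside. The accessible disks are thus $D_+=\{2I_+<1\}$ and
$D_-=\{2RI_-<1\}$. One traversal of a section acts as the twist
$T_\pm:\phi_\pm\mapsto\phi_\pm+\Psi_\pm(I_\pm)$, with
\begin{equation}\label{Psi}
\Psi_+(I)=\frac{LR}{\alpha\sqrt{1-2I}},\qquad
\Psi_-(I)=\frac{2R^{3/2}}{\alpha\sqrt{1/R-2I}}.
\end{equation}
At the end of a traversal the particle crosses into the other section if
$z\in S=D_+\cap D_-$, and is reflected otherwise. Void I is the disk
$A<R-1$, whose edge touches $D_+$ at $(1,0)$.

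We factor out the parity of the particle. A \emph{crossing} into section
$\sigma=\pm$ is then a point $(z,\sigma)$ of $\mathcal M=S\times\{+,-\}$.
It is an \emph{exit} if $\sigma=+$ and an \emph{entry} if $\sigma=-$. The
next crossing is
\[
f(z,\sigma)=(T_\sigma^kz,-\sigma),
\]
where $k\ge1$ is the first return time of $z$ to $S$ under $T_\sigma$.
The map $f$ is invertible almost everywhere and preserves the normalized
area $\PP$. We write $\EE$ for the corresponding average. Time reversal
$\iota(x,y,\sigma)=(x,-y,-\sigma)$ satisfies $\iota f\iota=f^{-1}$.
Outside Void I the flow is, up to a null set, a suspension of $f$, with
Liouville measure proportional to $dt\,dx\,dy$. The exponent in Theorem
\ref{T1} is $\lambda=\lim n^{-1}\log\|Df^n\|$. The mean time between
crossings is finite, so the exponent per unit time is positive whenever
$\lambda$ is.

\section{Islands at the Edge of Void I}\label{islands}

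We look for orbits that leave the interaction region close to $(1,0)$,
stay outside for about $m$ oscillator periods, and then make $k$ inside
traversals during about $l$ periods. Fix a compact interval
$\mathcal J\subset(0,\alpha^2/2)$. All estimates in this section are
uniform for $E$ in a neighborhood of $\mathcal J$.

\subsection{Resonant energies}

For large $m$ let $J_m=r^2/2$ solve $\Psi_+(J_m)=2\pi m$. The outside
speed is then $p_+=L/2\pi m$. We have $1-r^2\asymp m^{-2}$ and
$s:=\Psi_+'(J_m)\asymp m^3$, and $\Psi_+''=O(m^5)$ within a distance
$cm^{-2}$ of $J_m$. The inside circle through $(r,0)$ has action
$I_m=J_m/R-r$ and rotation number
\[
\rho_m(E)=\frac{\Psi_-(I_m)}{2\pi R}
=\frac1\pi\Bigl(p_+^2+2\alpha\sqrt{2E-p_+^2}\Bigr)^{-1/2}.
\]
Thus $-\rho_m'(E)\asymp1$. Since $2E<\alpha^2$, we also have
\begin{equation}\label{rhom}
\rho_m=\rho_\infty+c(E)m^{-2}+O(m^{-4}),\qquad
\rho_\infty=\pi^{-1}(8\alpha^2E)^{-1/4},\quad c(E)>0.
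\end{equation}
Call $(k,l,m)$ \emph{admissible} if $k$ and $l$ are coprime,
$k\le\theta m$, and $\rho_m=l/k$ at some energy $E_{klm}\in\mathcal J$.
Here $\theta>0$ is a small constant, so $m$ is automatically large. Put
\[
\Delta(I)=k\Psi_-(I)-2\pi Rl,\qquad \mu=s\Delta(I_m),\qquad
\epsilon=\Delta'(I_m)/s\asymp k/m^3 .
\]
Near $E_{klm}$ we have $\mu\asymp km^3(E_{klm}-E)$. The condition
$1\le r\mu\le7/2$ therefore defines an interval $\mathcal W_{klm}$ of
energies. Both its length and its distance from $E_{klm}$ are of order
$1/km^3$. We claim that there is an island at all but finitely many
$E\in\mathcal W_{klm}$.

\subsection{The return map and its twist}

Write $\phi_+=Y/s$ and $I_+=J_m+Z/s^2$, with $Y,Z$ bounded. Then
\[
I_-=I_m+s^{-2}\mathcal K+O(s^{-4}),\qquad
\mathcal K=\tfrac r2Y^2-\gamma Z,\qquad \gamma=\tfrac1r-\tfrac1R>0 .
\]
The map $T_-^k$ is the time-one flow of the Hamiltonian $h(I_-)$ with
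$h'=\Delta$. The scaling multiplies areas by $s^3$, so in the variables
$Y,Z$ this Hamiltonian is
$\mu\mathcal K+\frac\epsilon2\mathcal K^2+O(m^{-6})$, up to a constant.
The map $T_+$ is $(Y,Z)\mapsto(Y+Z+O(m^{-4}),Z)$. Since
$cm^{-3}\le\epsilon\le Cm^{-2}$, we obtain
\begin{equation}\label{F}
F:=T_+T_-^k=F_0\circ(\mathrm{id}+\epsilon X)+O(\epsilon/m)
\end{equation}
uniformly on bounded complex sets. Here $X$ is the Hamiltonian vector
field of $\mathcal K^2/2$, and $F_0$ is the affine map
\[
F_0(Y,Z)=(Y-\mu\gamma+Z',\,Z'),\qquad Z'=Z-r\mu\,(Y-\mu\gamma/2).
\]
Its fixed point is $(Y_0,Z_0)=(\mu\gamma/2,\mu\gamma)$, and its linear
part has trace $2-r\mu\in[-3/2,1]$. Hence $F$ has an elliptic fixed point
nearby, which depends analytically on $E$. The trace at this point equals
$-1$ at some $E_*$ in the interior of $\mathcal W_{klm}$.

We check that $F$ describes the true motion. The entry and exit points
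lie in $S$, because they have $x>0$ and $1-2I_+\asymp m^{-2}$. The arc of
their inside circle that lies in $D_+$ subtends an angle $O(1/m)$ at
$(R,0)$. Since $k$ and $l$ are coprime, the $k-1$ intermediate impacts
occur at angles at least $2\pi/k-O(1/s)$ from the middle of this arc. For
small $\theta$ they are therefore all reflections.

As $F_0$ is affine, the twist comes entirely from the small terms in
(\ref{F}). Choose a complex linear coordinate $w$, centered at the fixed
point, in which
\[
F(w)=\zeta w+a_{20}w^2+a_{11}w\bar w+a_{02}\bar w^2+\cdots .
\]
The coefficient of $w^2\bar w$ in the normal form of $F$ is
$2|a_{02}|^2/(\zeta^2-\bar\zeta)$ plus terms whose only denominators are
powers of $\zeta$ and $\zeta-1$ \cite{Kuz}. In terms of the displacements
$\delta Y,\delta Z$ from $(Y_0,Z_0)$, the cubic part of $\mathcal K^2/2$
is
\[
\tfrac r2\,\delta Y^2\,(rY_0\,\delta Y-\gamma\,\delta Z).
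\]
This is a product of three nonzero real linear forms, and each such form
has a nonzero coefficient of $\bar w$. The coefficient of $\bar w^3$ in
the product is thus bounded away from zero. By (\ref{F}),
$|a_{02}|\asymp\epsilon$.

The first Birkhoff coefficient therefore has a pole at $E_*$, where
$\zeta^3=1$. It is meromorphic in $E$, so it has only finitely many zeros
in $\mathcal W_{klm}$. Likewise $\zeta^3=1$ or $\zeta^4=1$ only at
finitely many energies. At all other energies in $\mathcal W_{klm}$ the
KAM theorem \cite{SM} surrounds the fixed point with invariant curves,
which fill a positive area. They give invariant tori of the flow, and the
claim is proved.

\subsection{The set of energies}

For fixed $k,l$, the windows $\mathcal W_{klm}$ converge as $m\to\infty$
to the solution of $\rho_\infty(E)=l/k$. These limits are dense in
$\mathcal J$, even under the restriction $k\ge n$. Take the interiors of
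the windows with $k\ge n$ and remove their finite exceptional sets. The
union $\mathcal O_n$ is open and dense in $\mathcal J$.

At an energy in the residual set $\bigcap_n\mathcal O_n$ there are islands
with arbitrarily large $k$ and $m$. Their $k$ impact points are almost
equally spaced on a circle whose radius tends to $R-1$. They thus
accumulate on the entire edge of Void I.

It remains to bound the dimension of $\bigcap_n\mathcal O_n$. For almost
every $E\in\mathcal J$, continued fractions give reduced
$l/k>\rho_\infty(E)$ with $k\to\infty$ and $k^2(l/k-\rho_\infty)\to0$.
Choose $m$ with $\rho_{m+1}(E)<l/k\le\rho_m(E)$. By (\ref{rhom}),
$m/k\to\infty$, so the triple is eventually admissible, and
\[
|E-E_{klm}|\le Cm^{-3}\le C(km^3)^{-3/4}.
\]
We now use the mass transference principle \cite{BV}. Suppose intervals
have radii $r_i\to0$, and that the concentric intervals of radii $r_i^d$
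cover almost every point of a given interval infinitely often. Then the
points covered infinitely often by the original intervals form a set of
dimension at least $d$. We have just verified the hypothesis for the
windows and every $d<3/4$. Only countably many energies are exceptional
in some window, or lie in infinitely many windows with bounded $k$. Hence
$\dim\bigcap_n\mathcal O_n\ge3/4$. Since $\mathcal J$ is arbitrary,
Theorem \ref{T2} follows.

\section{Expansion Between Crossings}\label{exp}

From now on $R$ is large. The letters $C$ and $c$ denote positive
constants independent of $R$.

\subsection{One step}

Let $z_n=(x_n,y_n)$ be the successive crossings. Step $n$ leads from
$z_n$ to $z_{n+1}$. We denote by $w_n=(I,\phi)$ the coordinates of $z_n$
in the chart of the section just left, and by $(J,\vartheta)$ its
coordinates in the chart of the section entered. The step is
\begin{equation}\label{step}
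w\mapsto\bigl(J(w),\ \vartheta(w)+k\Psi_\sigma(J(w))
-l\times\text{period}\bigr),
\end{equation}
and we call the pair $(k,l)$ its \emph{branch}. From (\ref{charts}),
\begin{equation}\label{dJ}
|\partial_\phi J|=|y|,\qquad \sgn\partial_\phi J=\sgn\phi .
\end{equation}
Also $(I_-,\phi_-)=(-x,y)+O(1/R)$ on bounded sets.

For an outside step set $\bar k=1$ and $\Lambda_n=R$. For an inside step
set $\bar k=R$ and $\Lambda_n=R^{5/2}$. These are the typical number of
traversals and the typical shear. Let $B_n$ be the largest of the numbers
\[
2,\quad \frac{k}{\bar k},\quad \frac{\bar k}{k},\quad \frac1{|y_n|},\quad
\frac1{|y_{n+1}|},\quad
\frac1{\operatorname{dist}(T_\sigma^iz_n,\partial S)}\quad(0\le i\le k).
\]
It is unchanged when the step is reversed in time.

\begin{lemma}\label{one}
There is a constant $C_0$ with the following properties, where $B=B_n$
and $\Lambda=\Lambda_n$.

(a) $\PP(B>t)\le C/t$.

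(b) The branch extends holomorphically to the complex ball of radius
$B^{-C_0}$, on which its first two derivatives are bounded by
$\Lambda B^{C_0}$. The initial point may be given in either chart or in
Cartesian coordinates. The changes between these coordinates at $z_n$ and
$z_{n+1}$ are holomorphic on such balls, with derivatives bounded by
$B^{C_0}$. Moreover $k\Psi_\sigma'\ge\Lambda B^{-C_0}$, and
$\|Df\|\le\Lambda B^{C_0}$ in Cartesian coordinates.

(c) Real points within $B^{-C_0}/\Lambda$ of $z_n$ follow the same
branch. On this ball $\log B$ and $Df$ are Lipschitz with constant
$\Lambda^2B^{C_0}$.
\end{lemma}

\begin{proof}
(a) The sets $T_\sigma^i\{k\ge i\}$, $i\ge1$, are disjoint. Their total
area is $O(\bar k)$, which gives the bound for $k/\bar k$. By the same
disjointness, the steps that come within $1/t$ of $\partial S$ have area
$O(1/t)$. The bound for $1/|y|$ is clear.

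For $\bar k/k$ only inside steps matter. The rotation number
$\rho=\Psi_-/2\pi R$ is convex on $(-1,1/2R)$, with $\rho'\ge1$.
Consequently
\begin{equation}\label{dens}
|\{I_-:\rho(I_-)\bmod1\in Z\}|\le C|Z|
\end{equation}
for every measurable $Z$. Since $|\phi_-|\le1.1$ on $S$, the event $k=i$
forces $i\rho$ to lie within $1/R$ of an integer. It thus has probability
$O(1/R)$, and we sum over $i\le R/t$.

(b), (c) The bound on $|y|$ keeps both endpoints away from the origin and
from the cut of $\phi_+$, the only singularities of the charts. The bound
on the distance to $\partial S$ keeps $J$ at distance $c/B$ from the
singularity of $\Psi_\sigma$. So (b) follows from (\ref{charts}) and
(\ref{Psi}). A displacement of $z_n$ moves each point $T_\sigma^iz_n$ by
at most $\Lambda B^C$ times as much, and this gives (c).
\end{proof}

\subsection{Losses and hyperbolic times}

Let $A_{m,n}$ be the derivative from time $m$ to time $n$, in Cartesian
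coordinates. Put
\begin{gather*}
b_i=\log_RB_i,\qquad a_i=\log_R\Lambda_i+(C_0+1)b_i,\qquad
g(m,n)=\log_R\|A_{m,n}\|,\\
\LL(m,n)=\sum_{m\le i<n}a_i-g(m,n)\ \ge\sum_{m\le i<n}b_i .
\end{gather*}
We call $\LL$ the \emph{loss}. Since inside and outside steps alternate,
$\log_R\Lambda_i$ has average $7/4$. For a unit vector $v_0$, write
$v_i=A_{0,i}v_0$ and $t_i=d\phi(v_i)$, and define
\[
e_i=a_i-\log_R\bigl(|v_{i+1}|/|v_i|\bigr)\ \ge b_i .
\]

If all the $b_i$ are at most a small number $\beta$, then
\begin{equation}\label{cone}
e_i\le C\beta\qquad\text{for } v_0=\partial_x .
\end{equation}
Indeed, $|dJ(v_0)|\ge R^{-C\beta}$. Whenever
$|dJ(v_i)|\ge R^{-C\beta}|v_i|$, formula (\ref{step}) shows that the
vector is stretched by at least $\Lambda_iR^{-C'\beta}$ and acquires a
slope $dI/d\phi=O(R^{-1/2})$. By (\ref{dJ}) it then satisfies the
original inequality again.

Call a time $j\ge1$ \emph{hyperbolic} for $v_0$ if
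$e_i+\dots+e_{j-1}\le\eta(j-i)$ for all $0\le i<j$. By the lemma of Pliss
\cite{Pliss}, at most $\eta^{-1}\sum_{i<n}e_i$ of the times $j\le n$ are
not hyperbolic. We fix $\eta$ so small that each of the finitely many
products $C\eta$ below is less than $10^{-3}$. None of these constants
$C$ depends on $\eta$.

Let $v_0^\perp$ be a unit normal to $v_0$, and put
$\omega_0=\omega(v_0,v_0^\perp)=\pm1$. On the line
$z(\theta)=z_0+\theta v_0$, define $u_j(\theta)$ by requiring that the
image of $v_0^\perp+u_jv_0$ at time $j$ lie in the kernel of $dJ$. This
is a finite-time stable direction.

\begin{lemma}\label{curve}
Let $j$ be hyperbolic for $v_0$. There is $\kappa=C\eta$ such that the
following hold for $|t_j\theta|\le R^{-\kappa}$.

(a) The orbit of $z(\theta)$ follows the branches of $z_0$ up to time $j$.
At each time $i<j$ it is within $R^{-(j-i)/2}$ of $z_i$, and
$\partial_\theta w_j=t_j[(0,1)+O(R^{-1/2})]$.

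(b) With $\phi_j$ the angle of $z_j$, the third and fourth derivatives of
$u_j$ are
\[
u_j^{(3)}=\omega_0t_j\Gamma_3,\qquad
u_j^{(4)}=-\omega_0t_j^2\sgn(\phi_j)\Gamma_4,\qquad
R^{-C\eta}\le\Gamma_3,\Gamma_4\le R^{C\eta}.
\]
\end{lemma}

\begin{proof}
Use Cartesian coordinates at time $0$ and the coordinates $w_i$
afterwards. Take $h=t_j\theta$ as the parameter, and divide all the $v_i$
by $t_j$. Put $P_i=R^{a_i+\dots+a_{j-1}}\ge R^{j-i}$. Hyperbolicity and
Lemma \ref{one} give, for $i<j$,
\[
B_i\le P_i^\eta,\qquad |v_i|\le P_i^{C\eta-1},\qquad
v_j=(0,1)+O(R^{-1+C\eta}).
\]
Continue the curve by the holomorphic branches $f_i$ of the base orbit.
We claim that $w_{i+1}(h)$ is defined for complex $|h|\le P_i^{0.9}$, and
that
\begin{equation}\label{ind}
\Delta_{i+1}:=P_{i+1}|w_{i+1}'(h)-v_{i+1}|\le5|h|P_i^{C\eta-1}.
\end{equation}
We have $\Delta_0=0$. If $\Delta_i\le1$, then $|w_i'|\le2P_i^{C\eta-1}$.
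So $w_i(h)$ stays in the ball of Lemma \ref{one}(b), and
\[
\Delta_{i+1}\le\Delta_i+P_{i+1}R^{a_i}|w_i(h)-w_i(0)|\,|w_i'|
\le\Delta_i+4|h|P_i^{2C\eta-1}.
\]
Since $P_i\ge RP_{i+1}$, summation proves (\ref{ind}).

Now $P_i\ge\Lambda_iP_{i+1}$ and $P_i^{C\eta}\le R^{3C\eta}P_{i+1}$. For
real $|h|\le R^{-\kappa}$ with a suitable $\kappa$, the point $w_i(h)$
thus stays in the ball of Lemma \ref{one}(c). This proves (a).

For (b), let $n_i(h)$ be the image of $t_jv_0^\perp$ at time $i$. For a
covector $\xi$ at that time put $U[\xi]=-\xi(n_i)/\xi(w_i')$. At time $j$
we have $U[dJ]=t_j^2u_j$. Since $\omega(w_i',n_i)=\omega_0$,
\begin{equation}\label{wr}
U[\xi]-U[\xi']=\omega_0\,\frac{(\xi\wedge\xi')/\omega}{\xi(w_i')\,\xi'(w_i')}.
\end{equation}
Let $\xi_i$ be the pullback of $d\phi$ from time $j$ to time $i$ along the
base orbit, and set $U_i=U[\xi_i]$. Then $|\xi_i|\le P_i$,
$\xi_i(v_i)=1$, and $U_0$ is constant. Apply (\ref{wr}) to $\xi_i$ and
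$\xi_{i+1}Df_i(w_i(h))$. With (\ref{ind}) this gives
$|U_{i+1}-U_i|\le2P_i^2$ on the disk $|h|\le P_i^{0.9}$. By Cauchy's
estimates, for $d=3,4$ and $|h|\le1$,
\[
|U_j^{(d)}|\le C\sum_{i<j}P_i^{2-0.9d}\le CR^{-0.7}.
\]

Next apply (\ref{wr}) to $dJ$ and $d\phi$ at time $j$. For complex
$|h|\le2R^{-\kappa}$ we get
\[
U[dJ]-U_j=\omega_0G(\phi_j+h)+O(R^{-1/2+C\eta}).
\]
Here $G$ is the value of $\partial_IJ/\partial_\phi J$ at $R=\infty$, with
$I$ fixed at its value at $z_j$. At an exit $J=(I^2+\phi^2)/2$ with $I<0$,
so
\[
G=I/\phi,\qquad G'''=-6I/\phi^4,\qquad G''''=24I/\phi^5 .
\]
At an entry $J=-\sqrt{2I}\cos\phi$ with $|\phi|<\pi/2$. Writing
$\varsigma=\cot\phi$, we find
\[
G=-\frac{\varsigma}{2I},\qquad
G'''=\frac{(1+\varsigma^2)(1+3\varsigma^2)}{I},\qquad
G''''=-\frac{4\varsigma(1+\varsigma^2)(2+3\varsigma^2)}{I}.
\]
In both cases $G'''>0$ and $G''''$ has the sign of $-\phi$. Their absolute
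values lie between $R^{-C\eta}$ and $R^{C\eta}$, because $B_{j-1}\le R^\eta$
implies $x_j,|y_j|\ge R^{-\eta}/2$. Cauchy's estimates make the error terms
negligible, and (b) follows.
\end{proof}

\section{Cancellations Are Rare}\label{cancel}

\begin{lemma}\label{can}
There are $\delta_0,c,s_*>0$ such that, for all large $R$ and all
$s\ge s_*$,
\[
\PP\bigl\{\LL(-s,0)\le\delta_0s,\ \ \LL(0,s)\le\delta_0s,\ \
g(-s,s)\le s\bigr\}\le R^{-cs}.
\]
\end{lemma}

\begin{proof}
Fix three directions at mutual angles $\pi/3$. At each point of the event,
one of them, $v_0$, is stretched by at least half the norm under both
$A_{0,s}$ and $A_{0,-s}$. By Fubini's theorem it suffices to estimate the
measure of such points on a line parallel to $v_0$.

We call the forward orbit of $z_0$ and the forward orbit of $\iota z_0$
the two \emph{legs}. Quantities on the second leg carry a prime. Time
reversal preserves the slopes $u$, but $\omega_0'=-\omega_0$. On each leg
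$\sum_{i<s}e_i\le\delta_0s+1$.

\emph{The two stable directions almost agree.} Choose $u_\infty$ so that
$\zeta_0=v_0^\perp+u_\infty v_0$ has its image $\zeta_s$ orthogonal to
$v_s$. Then $|\zeta_s|=1/|v_s|$. Define $u_\infty'$ and $\zeta_0'$ in the
same way from the past. Following $\zeta_0'$ from time $-s$ to time $s$
gives $\|A_{-s,s}\|\ge|u_\infty-u_\infty'||v_s||v_s'|$. For small
$\delta_0$ we have $|v_s|,|v_s'|\ge R^{1.7s}$, and so
\begin{equation}\label{agree}
|u_\infty-u_\infty'|\le R^{-2.4s}.
\end{equation}

Call an index $0<j<s$ \emph{regular} if the average of $e_i$ is at most
$\eta$ over every subinterval of $[0,s]$ with an endpoint at $j$. Such an
index is hyperbolic, and $|t_j|$ and $|v_j|$ agree up to a factor
$R^{C\eta}$. We claim that
\begin{equation}\label{tail}
|u_\infty-u_j|\le R^{C\eta}/(\Lambda_jt_j^2).
\end{equation}
Put $\mu_i=\langle\zeta_i,v_i\rangle/|v_i|^2$. The component of $\zeta_i$
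normal to $v_i$ has length $1/|v_i|$, so
$|\mu_{i+1}-\mu_i|\le R^{e_i}|v_i|^{-2}$. Summing backward from $\mu_s=0$
and using regularity gives $|\zeta_{j+1}|\le R^{C\eta}/|v_{j+1}|$. Since
$J$ is conserved during step $j$, the same bound holds for $dJ(\zeta_j)$.
Now $u_\infty-u_j=dJ(\zeta_j)/dJ(v_j)$, and (\ref{tail}) follows.

\emph{Tests.} A pair $(j,j')$ of regular indices, one on each leg, has
\emph{scale} $t=\max(|t_j|,|t'_{j'}|)$. We call it a \emph{test} if
$t\le R^{s+10}$ and the following two conditions hold.

(i) Both $\Lambda_jt_j^2$ and $\Lambda'_{j'}(t'_{j'})^2$ are at least
$R^{0.2}t^2$.

(ii) Either $|t_j|$ and $|t'_{j'}|$ differ by a factor of at least
$R^{0.05}$, or $t_jt'_{j'}>0$, or $\phi_j\phi'_{j'}>0$.

Suppose $(j,j')$ is a test at $\theta_0$, and consider the window
$|\theta-\theta_0|\le R^{-\kappa}/t$. By Lemma \ref{curve}(b), the
function $F=u_j-u'_{j'}$ satisfies
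\[
F^{(3)}=\omega_0\bigl(t_j\Gamma_3+t'_{j'}\Gamma_3'\bigr),\qquad
F^{(4)}=-\omega_0\bigl(t_j^2\sgn(\phi_j)\Gamma_4
+(t'_{j'})^2\sgn(\phi'_{j'})\Gamma_4'\bigr).
\]
By (ii), $|F^{(d)}|\ge R^{-C\eta}t^{d-2}$ throughout the window, for
$d=3$ or for $d=4$. On the other hand, consider any point of the event in
this window at which $(j,j')$ is also a test. Its scale is $t(1+o(1))$,
so (i), (\ref{agree}) and (\ref{tail}) give $|F|\le R^{-0.2+C\eta}t^{-2}$
there.

If $|F^{(d)}|\ge M$ on an interval, the set $\{|F|\le\epsilon\}$ consists
of at most $d+1$ intervals, of total length at most $C(\epsilon/M)^{1/d}$
\cite{CCW}. The points just described are therefore covered by five
intervals that occupy a fraction at most $R^{-0.04}$ of the window.

\emph{There are many tests.} Let $\tau_j=\log_R|v_j|$. We have
$|\tau_{j+1}-\tau_j|\le5/2+Ce_j$. By Pliss's lemma, the indices within
distance $10$ of an irregular one contribute at most
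$C(\delta_0s/\eta+1)\le s/10$ to the variation of $\tau$. Hence the levels
in $[0,s]$ that both legs cross in the middle of a run of regular indices
have measure at least $0.8s$. Select $n=\lfloor s/50\rfloor$ of them, at
mutual distances at least $20$.

Along such a run, $\log_R|t_j|$ increases by $1+O(\eta)$ from an exit to
an entry, and by $5/2+O(\eta)$ from an entry to an exit. So near each
selected level there are two entries, one on each leg, whose values of
$\log_R|t|$ differ by some $\Delta\in[0,1.8]$. There are three cases.
\begin{itemize}
\item If $0.1\le\Delta\le1.1$, the two entries form a test.
\item If $\Delta>1.1$, the lower entry and the exit preceding the higher
entry form a test.
\item If $\Delta<0.1$, then both the pair of entries and the pair of
preceding exits satisfy (i). Suppose the exits violate (ii), so that their
$t$'s have opposite signs and so do their $\phi$'s. Since
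$\Psi_\sigma'>0$, equations (\ref{step}) and (\ref{dJ}) give
\begin{equation}\label{sign}
\sgn t_{j+1}=\sgn(\phi_jt_j).
\end{equation}
The two entries then have $t$'s of the same sign, and they form a test.
\end{itemize}
We thus obtain $n$ tests whose successive scales grow by at least a factor
$R$. Their indices increase on each leg, so there are at most $4^s$
possible patterns of indices.

\emph{Covering.} Fix a pattern, and let $Z$ be the set of points of the
event on our line that realize it. Let $Z_i$ be the union, over
$\theta\in Z$, of the $i$th windows shrunk by a factor $5$ about their
centers. Vitali's lemma gives disjoint shrunk windows whose full windows
cover $Z$. In each full window, $Z$ lies in five intervals of relative
length at most $R^{-0.04}$, and the windows of the next test are smaller
by a factor at least $R/2$. Hence $|Z_{i+1}|\le CR^{-0.04}|Z_i|$. The
probability in the lemma is therefore at most
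$C4^s(CR^{-0.04})^{n-1}\le R^{-cs}$.
\end{proof}

\section{Decoupling of Distant Times}\label{decouple}

We will need a few thresholds that the dynamics seldom approaches. For any
random variable $\xi$ and any fixed interval, the integral of
$\EE|\xi-\tau|^{-1/2}$ over $\tau$ in that interval is bounded. The
interval thus contains a value $\tau$ with
\begin{equation}\label{generic}
\PP(|\xi-\tau|\le t)\le C\sqrt t\qquad\text{for all }t>0 .
\end{equation}
We call such a threshold \emph{generic}. Choose $B_*\in[30,60]$ so that
$\log B_*$ is generic for $\log B_0$. A time $j$ is a \emph{renewal} if
$B_{j-1},B_j\le B_*$.

\begin{lemma}\label{ren}
There are $c_0,c_1,c>0$ such that, with $\ell_0=\lceil c_1\log R\rceil$,
the interval $[0,\ell_0)$ contains at least $c_0\ell_0$ renewals, except
with probability $R^{-c}$.
\end{lemma}

\begin{proof}
Call an outside step \emph{standard} if $k=1$ and its arrival angle lies
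in $[\pi/4,\pi/3]$. Call an inside step standard if $R/2\le k\le R$, the
integers $k,l$ are coprime, and its arrival angle lies in $[0.5,0.6]$. In
the latter case the intermediate impacts have $|\phi_-|\ge2\pi-1.1$ modulo
$2\pi R$, so they are far from $S$.

Consider five consecutive standard steps, beginning with an outside one.
After the first, $x\le1/\sqrt2$. After the second, $0.49\le|z|\le0.93$.
The next three crossings have $x\ge0.23$, $|y|\ge0.34$ and $|z|\le0.93$.
The last two steps therefore have $B\le20$, and produce a renewal.

Fix a small $\beta\ll\eta$. Let $\mathcal E$ be the event that, for some
$i\le\ell_0$, either $b_i>\beta$ or the arrival angle is within
$R^{-1/20}$ of an end of one of the two target intervals. Then
$\PP(\mathcal E)\le C\ell_0R^{-c}$. Let $1\le j<\ell_0$, and let
$\mathcal H$ be an event determined by the type of $z_0$ and by which of
the steps before $j$ are standard. Assume that on $\mathcal H$ step $j$ is
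outside, or else follows a standard outside step. We claim that
\begin{equation}\label{doeb}
\PP(\mathcal H\cap\{\text{step $j$ is standard}\})
\ge c\,\PP(\mathcal H\setminus\mathcal E).
\end{equation}

Off $\mathcal E$, the time $j$ is hyperbolic for $\partial_x$, by
(\ref{cone}). By Lemma \ref{curve}(a), each point of
$\mathcal H\setminus\mathcal E$ is the center of a horizontal segment
$|t_j\theta|\le R^{-1/10}$ that is contained in $\mathcal H$. Along this
segment the departure angle $\vartheta$ at time $j$ varies by $o(1)$,
while $\Psi_\sigma(J)$ sweeps at least $R^{0.3}$ periods at an almost
constant rate.

An outside step is thus standard on a fraction $1/24+o(1)$ of the segment.
For an inside step, each reduced fraction $l/k$ with $R/2\le k\le R$
contributes an interval of rotation numbers of length at least $c/(Rk)$ on
which the arrival angle lies in $[0.5,0.6]$. The arrival point is in $S$
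because $x\le1/\sqrt2+o(1)$. These intervals are disjoint, and there are
at least $cR^2$ of them modulo one. So again a fixed fraction of the
segment is standard. Vitali's lemma on each horizontal line now gives
(\ref{doeb}).

Divide the steps into groups of six. Let $N_i$ count those among the first
$i$ groups that contain five standard steps as above. Five applications of
(\ref{doeb}) give
$\EE e^{-N_{i+1}}\le(1-c)\EE e^{-N_i}+C\PP(\mathcal E)$. For small $c_1$
the final count $N$ therefore satisfies $\EE e^{-N}\le2e^{-c'\ell_0}$.
Markov's inequality completes the proof.
\end{proof}

Call the window $[m-w,m+w]$ \emph{light} if its $b_i$ sum to at most
$20w$. By Lemma \ref{one}(c) there is a constant $C_2$ with the following
property. If the window is light and $z_m$ is moved by at most
$R^{-C_2w}$, then every $\log B_i$ and every $g(i,i')$ within the window
changes by at most $R^{-w}$. We say that a random variable $X\in[0,1]$ is
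\emph{local at} $(m,w)$ if it is unchanged by all such displacements,
whenever the window is light and the orbit lies outside a fixed set of
probability at most $R^{-w/4}$.

\begin{lemma}\label{bridge}
There are $\delta_1,C_3,C>0$ with the following property. Let
$w\ge\ell_0$ and $n-m\ge C_3w$. Let $X$ be local at $(m,w)$ and $X'$ local
at $(n,w)$. Let $\mathcal F$ be the event that both windows are light,
that $\LL(m,n)\le\delta_1(n-m)$, and that the middle third of $[m,n]$
contains at least $c_0(n-m)/10$ renewals. Then
\[
\EE[XX'1_{\mathcal F}]\le C\,\EE X\,\EE X'+2R^{-w/4}.
\]
\end{lemma}

\begin{proof}
By passing to level sets we may assume that $X$ and $X'$ are indicators.
We discard the two exceptional sets. One of the two coordinate directions
at time $m$ is stretched by at least $\|A_{m,n}\|/\sqrt2$, and the same
holds backward from time $n$. We treat the four possible choices
separately.

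For small $\delta_1$, Pliss's lemma leaves at least $c_0(n-m)/20$ renewals
$j$ in the middle third such that $j-1$ is hyperbolic for the forward
vector and $j+1$ is hyperbolic for the backward one. Call this property
$\mathcal F_j$. By averaging over $j$, it suffices to show that
\begin{equation}\label{prod}
\EE[XX'1_{\mathcal F\cap\mathcal F_j}]\le C\,\EE X\,\EE X'
\end{equation}
for each fixed $j$.

Apply Lemma \ref{curve}(a) at time $j-1$ to the line through $z_m$. Then
follow step $j-1$, which has $B_{j-1}\le B_*$, using (\ref{step}) and
Lemma \ref{one}(c). We obtain a curve through $z_j$ that extends a fixed
distance on both sides. It makes an angle $o(1)$ with the level curves of
the action of step $j-1$, and the stretching since time $m$ varies along
it by a bounded factor. Its preimage at time $m$ lies within
$R^{-(j-1-m)/2}\le R^{-C_2w}$ of $z_m$. Hence $X=1$ on this whole
\emph{past curve}. In the same way we get a \emph{future curve} on which
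$X'=1$, almost parallel to the level curves of the other action.

Since $|y_j|\ge1/B_*$, the two actions are uniformly regular coordinates
near $z_j$. Divide the possible positions of $z_j$ into a bounded number
of small squares in these coordinates, and fix one square. Trim the past
curves to graphs over one of its sides, and the future curves to graphs
over the other. Call their unions $\mathcal U$ and $\mathcal U'$. Graphs
in one family are equal or disjoint, because they come from parallel
lines. Two graphs from different families meet at most once, at an angle
bounded below.

The past graphs are pieces of level sets of the function $U$ that labels
the lines at time $m$. By preservation of area, $|\nabla U|$ equals the
stretching factor, so it is constant along each graph up to a bounded
factor. The coarea formula gives
\[
\PP(\mathcal U)\asymp\int dU\sum_{\text{graphs}}|\nabla U|^{-1},
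\]
and similarly for $\mathcal U'$ with a function $U'$. The change of
variables $z\mapsto(U,U')$ has Jacobian comparable to
$|\nabla U||\nabla U'|$. Therefore
\[
\PP(\mathcal U\cap\mathcal U')\le C\,\PP(\mathcal U)\PP(\mathcal U')
\le C\,\EE X\,\EE X'.
\]
Summing over the squares proves (\ref{prod}).
\end{proof}

\section{The Emergence of Chaos}\label{chaos}

We now pass from short to long times. An isolated defect will cost a loss
proportional to its length, by Lemma \ref{can}. Two defects will seldom
combine, by Lemma \ref{bridge}.

Fix $\delta>0$, small compared with $\delta_0$, $\delta_1$ and $1/C_0$.
Choose a generic threshold $\beta\asymp\delta$ for $b_0$, so small that
$C\beta\le\delta$ in (\ref{cone}). Then choose, in this order, integers
$W\ge\max(20,5C_3)$, $V\gg W/\delta$ and $K\gg V$, and a power of two
$Q\gg K/\delta$. From now on $C$ and $c$ may depend on these numbers.

\subsection{Good blocks}

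The \emph{blocks} of level $\nu$ are the intervals
$[i\ell_\nu,(i+1)\ell_\nu)$, where $\ell_\nu=Q^\nu\ell_0$. Let $Y$ denote
the average of $(b_i-1)_+$ over a block. There are two kinds of
\emph{accident} at level $\nu$:
\begin{enumerate}
\item[(A1)] At an endpoint $p$ of a block, with $s=V\ell_\nu$,
\[
s^{-1}\max\{\LL(p-s,p)/\delta_0,\ \LL(p,p+s)/\delta_0,\ g(p-s,p+s)\}
\le\tau_\nu .
\]
\item[(A2)] Two adjacent blocks have $Q|Y-Y'|>\tau_\nu'$.
\end{enumerate}
The thresholds $\tau_\nu,\tau_\nu'\in[1/2,1]$ are chosen to be generic.
Let $\epsilon_\nu$ be $R^{-\ell_\nu}$ plus the probabilities of the two
accidents at a given place. Then
\begin{equation}\label{eps}
\sum_\nu\epsilon_\nu\le CR^{-c}.
\end{equation}
For (A1) this follows from Lemma \ref{can}. For (A2), note that adjacent
averages $Y_\ell,Y_\ell'$ over $\ell$ steps satisfy
$\EE(Y_\ell-Y_\ell')^2=4(\EE Y_\ell^2-\EE Y_{2\ell}^2)$. The sum over
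$\ell=2^j\ell_0$ telescopes, and it is at most $4\EE(b_0-1)_+^2\le C/R$.

We declare each block \emph{good} or \emph{bad}, and give each good block
a \emph{damage} $D$. A block of level $0$ is good if all its $b_i$ are at
most $\beta$ and it contains at least $c_0\ell_0$ renewals. Its damage is
$0$. A block of any level is \emph{suspect} if it is bad, or if it is good
with $D>\delta/2$.

A block $\mathsf P$ of level $\nu+1$ has $Q$ children of level $\nu$. Let
$\mathsf P^*$ be the union of $\mathsf P$ and its two neighbors. We call
$\mathsf P$ good if $\mathsf P^*$ contains no accident of level $\nu$, and
all the suspect blocks of level $\nu$ in $\mathsf P^*$ lie among $3W$
consecutive ones. In that case we put
\begin{equation}\label{dam}
D(\mathsf P)=\frac1Q\Bigl(\sum_{\text{good children}}D
+K\,1_{\{\text{some child is bad}\}}\Bigr).
\end{equation}
By induction, $D\le\delta/2+(3W\delta+K)/Q\le\delta$. Also by induction,
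at most a fraction $D$ of the level $0$ blocks inside a good block are
bad.

\begin{lemma}\label{det}
Any union of consecutive good blocks of level $\nu$ has loss at most
$\sum(\delta+D)\ell_\nu$, the sum being taken over these blocks.
\end{lemma}

\begin{proof}
For $\nu=0$ this is (\ref{cone}). Assume it for $\nu$, and consider a run
of good blocks of level $\nu+1$. Its bad children form clusters, each
spanning at most $3W$ children, with at least $Q$ good children between
consecutive clusters.

On a good child the average of $b_i$ is at most $2\delta$. Since (A2) does
not occur, this average is at most $5$ on every child. Appending any child
to an interval thus raises the loss by at most $C'\ell_\nu$, where $C'$
depends only on $C_0$. Our choice of $V$ makes the cost
$3WC'\ell_\nu$ of a cluster at most $\delta s$, where $s=V\ell_\nu$. If a
cluster begins within $2s$ of an end of the run, we cut it off together
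with that end, at a cost of at most $3C's$.

Split what remains at the left endpoints of the clusters, which we call
\emph{cuts}. Each piece obeys the induction hypothesis with an extra cost
of at most $\delta s$. Put
\[
(a|b)_p=\tfrac12\bigl[g(a,p)+g(p,b)-g(a,b)\bigr].
\]
Joining $[a,p]$ to $[p,b]$ raises the loss by $2(a|b)_p$. We will show
that $(a|b)_p\le2s$ when $p$ is a cut and $a,b$ are ends of pieces. The
total extra cost per cluster is then at most $K\ell_\nu$. Each parent
meets at most one cluster, so (\ref{dam}) completes the induction.

The function $2g\log R$ is the distance between points of a sequence in
the hyperbolic plane. For large $R$ it follows \cite{GH} that
\begin{equation}\label{four}
(a|b)_p\ge\min\{(a|a')_p,(a'|b)_p\}-1
\end{equation}
for all times $a,a',b,p$. Subdivide the pieces at block endpoints $p_i$
into segments of length between $s$ and $2s$, with length exactly $s$ next
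to each cut. Every segment has $g\ge1.7s$. Let
$c_i=(p_{i-1}|p_{i+1})_{p_i}$.

If $p_i$ is not a cut, the induction hypothesis gives $c_i\le5\delta s$.
At a cut, both adjacent segments have loss at most $3\delta s$. Since (A1)
does not occur, $g(p_i-s,p_i+s)\ge s/2$, and so $c_i\le1.6s$. No two cuts
are adjacent, and therefore $g(p_{i-1},p_i)>c_{i-1}+c_i+3$ for all $i$.

Fix a subdivision point $a$. We show by induction on $i$ that
$(a|p_{i+1})_{p_i}\le c_i+1$ for $p_i>a$. The previous case gives
\[
(a|p_{i-1})_{p_i}=g(p_{i-1},p_i)-(a|p_i)_{p_{i-1}}>c_i+2,
\]
and (\ref{four}) then gives the assertion. Symmetrically,
$(p_{i+1}|b)_{p_i}>c_i+2$ for subdivision points $b>p_i$. One more use of
(\ref{four}) yields $(a|b)_{p_i}\le c_i+2\le2s$.
\end{proof}

\subsection{Most blocks are good}

\begin{lemma}\label{prob}
At every level, a given block is bad with probability at most $CR^{-c}$.
\end{lemma}

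\begin{proof}
Let $X=(D-\delta/4)_+$ on good blocks, and $X=0$ on bad ones. At level
$\nu$ we use the following quantities:
\begin{itemize}
\item $N_\nu(j)$, the probability that $j$ given consecutive blocks are
bad;
\item $\gamma_\nu=N_\nu(1)-N_\nu(2)$, the probability that a block is good
and the next one bad, which by stationarity equals the probability of the
reverse order;
\item $d_\nu=\EE[D1_{\rm good}]$, $\psi_\nu=\EE X^2$, and
$\mu_\nu=\gamma_\nu+\psi_\nu$;
\item $h_\nu$, the probability that a \emph{short gap} begins at a given
place, that is, a run of at most $W$ good blocks between two bad ones.
\end{itemize}
Call a good block \emph{marked} if it is suspect or has a bad neighbor.
This has probability at most $C\mu_\nu$. A \emph{bridge} is a run of more
than $W$ good blocks whose first and last blocks are marked.

The status, damage and marking of a block depend only on the steps within
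distance $3\ell_\nu$ of it. They are decided by $O(\ell_\nu)$ comparisons
with generic thresholds. By (\ref{generic}), they are local at either
endpoint of the block, with $w=5\ell_\nu$.

Now take a run of more than $W$ good blocks. By Lemma \ref{det}, its loss
per step is at most $2\delta$. Each of its blocks contains at least
$(1-\delta)c_0\ell_\nu$ renewals. Its two end windows are light unless
(A2) occurs in them. So Lemma \ref{bridge} applies. A given run is a
bridge with probability at most $C(\mu_\nu^2+\epsilon_\nu)$. Likewise, if
$X,X'$ belong to its two end blocks,
\begin{equation}\label{XX}
\EE[XX'1_{\text{the run is good}}]\le C(\EE X)^2+C\epsilon_\nu .
\end{equation}
We derive four recursive inequalities. Parents are denoted by
$\mathsf P_j$.

\emph{Short gaps.} Suppose $\mathsf P_1,\dots,\mathsf P_j$ is a short gap,
with no accident of level $\nu$ nearby. Since $\mathsf P_0$ is bad and
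$\mathsf P_1$ is good, $\mathsf P_{-1}$ has a suspect child. So does
$\mathsf P_{j+2}$. Between these two children, $\mathsf P_1^*$ contains
$Q$ consecutive children that are not suspect. The maximal such run, with
a good suspect block added at either end where there is one, is a bridge.
Hence
\begin{equation}\label{r1}
h_{\nu+1}\le C(\mu_\nu^2+\epsilon_\nu).
\end{equation}

\emph{Long bad runs.} Put $\pi_\nu=\mu_\nu^2+\epsilon_\nu+h_\nu$. Except
with probability $C\pi_\nu$, the range
$\mathsf P_{-5},\dots,\mathsf P_{15}$ contains no accident, bridge or
short gap of level $\nu$. Its bad children then form a single interval
$\mathcal I$, and all suspect children lie within $W$ of $\mathcal I$. If
$\mathcal I$ is empty, they lie among $W$ consecutive children. So if
$\mathsf P_j$ is bad, with $0\le j\le7$, then $\mathcal I$ has more than
$W$ children and comes within $W$ of $\mathsf P_j^*$.

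If $\mathsf P_1,\dots,\mathsf P_7$ are all bad, $\mathcal I$ must cover
$\mathsf P_4$. Thus
\[
N_{\nu+1}(7)\le N_\nu(Q)+C\pi_\nu\le N_\nu(8)+C\pi_\nu .
\]
If $\mathsf P_0$ is good and $\mathsf P_1$ is bad, then $\mathcal I$ has
at most $3W$ children in $\mathsf P_0^*$. It must therefore begin in one
of $\mathsf P_{-1},\dots,\mathsf P_3$. A given block is good and followed
by seven bad ones with probability $N_\nu(7)-N_\nu(8)$, so
\[
\gamma_{\nu+1}\le5Q[N_\nu(7)-N_\nu(8)]+C\pi_\nu .
\]
Combining the two bounds,
\begin{equation}\label{r2}
N_{\nu+1}(7)+\gamma_{\nu+1}/5Q\le N_\nu(7)+C\pi_\nu .
\end{equation}

\emph{Damage.} A good parent with a bad child has a good child next to a
bad one. This has probability at most $2Q\gamma_\nu$, and (\ref{dam})
gives
\begin{equation}\label{r3}
d_{\nu+1}\le d_\nu+C\gamma_\nu .
\end{equation}
If all the children are good, convexity gives
$X(\mathsf P)^2\le Q^{-2}\sum_{i,j}X_iX_j$. The pairs with $|i-j|<W$
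contribute at most $2W\psi_\nu/Q\le\psi_\nu/4$ to the mean. For the other
pairs we use (\ref{XX}), together with
$(\EE X)^2\le\psi_\nu\PP(X>0)\le4\psi_\nu d_\nu/\delta$. This yields
\begin{equation}\label{r4}
\psi_{\nu+1}\le(\tfrac14+Cd_\nu)\psi_\nu+C(\gamma_\nu+\epsilon_\nu).
\end{equation}

\emph{Conclusion.} Put $\rho_0=N_0(1)+\sum_\nu\epsilon_\nu$. By Lemmas
\ref{one} and \ref{ren} and by (\ref{eps}), $\rho_0\le CR^{-c}$. Initially
$d_0=\psi_0=0$ and $\gamma_0,h_0\le\rho_0$. Let
$\Sigma_n=\sum_{\nu\le n}\mu_\nu$.

Suppose $\Sigma_{n-1}$ is below a suitable constant. By (\ref{r3}), the
factor multiplying $\psi_\nu$ in (\ref{r4}) is then at most $1/2$ for
$\nu<n$. Summing (\ref{r1}), (\ref{r2}) and (\ref{r4}) over $\nu<n$ gives
\[
N_n(7)+\Sigma_n\le C(\rho_0+\Sigma_{n-1}^2).
\]
For large $R$, induction now shows that $N_n(7)+\Sigma_n\le2C\rho_0$ for
every $n$. Finally, $N_n(1)\le N_n(7)+6\gamma_n$.
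\end{proof}

\subsection{The exponent and the volume}

The $a_i$ are integrable, so $\lambda$ exists almost everywhere by the
subadditive ergodic theorem. By Lemma \ref{prob}, the block $[0,\ell_\nu)$
is good for infinitely many $\nu$, except with probability $CR^{-c}$. For
such points Lemma \ref{det} gives $\lambda\ge(7/4-2\delta)\log R$.

Conversely, $\lambda$ is at most $\frac74\log R$ plus $C_0$ times the time
average of $\log B_i$. Since $\EE B_0^{1/2}\le C$, the inequalities of
Jensen and Markov show that $\lambda\le(7/4+\delta)\log R$, except with
probability $CR^{-c}$. Now $\log R=\frac12\log(1/E)+O(1)$. The estimate of
Theorem \ref{T1} thus holds outside an invariant set
$\mathcal B\subset\mathcal M$ with $\PP(\mathcal B)\le CR^{-c_2}$. We may
assume $c_2\le1$.

It remains to pass from area to Liouville volume. In units where that
volume is $dt\,dx\,dy$, the circles of section $\pm$ with action in $dI$
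carry the volume $2\pi\Psi_\pm\,dI$. The outside thus has volume $O(R)$.
The inside, without Void I, has volume of order $R^{3/2}$. So the outside
can be neglected.

Put $t=R^{c_2/3}$, and discard the inside circles whose action is within
$1/t$ of either end of its range. They make up a fraction $O(t^{-1/2})$ of
the volume. On each remaining circle a traversal lasts at most
$C\sqrt{Rt}$, and the arc in $S$ has relative length at least
$ct^{-1/2}/R$.

By Dirichlet's theorem, the rotation number of such a circle is within
$1/(qt^2R)$ of a reduced fraction with denominator $q\le t^2R$. By
(\ref{dens}), the circles with $q<tR$ have actions of total measure
$O(1/t)$. They carry a fraction $O(t^{-1/2})$ of the volume, and we
discard them as well. On the other circles, any $q$ successive impacts
meet every arc of relative length $3/q$, so that $k\le q\le t^2R$.

On the circles that we have kept, an inside step therefore lasts at most
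$Ct^{5/2}R^{3/2}$. The trajectories through $\mathcal B$ occupy a fraction
of the volume that is at most
\[
C\bigl(R^{-1/2}+t^{-1/2}+t^{5/2}R^{-c_2}\bigr)\le CR^{-c_2/6}.
\]
Since $R=\alpha/\sqrt{2E}$, Theorem \ref{T1} is proved.

\section{Discussion and Summary}

The sharply divided phase space proposed in \cite{DPS} is an accurate
description of the model in the sense of volume. At every sufficiently
small energy, with no exceptional values, all but a fraction $O(E^c)$ of
the region outside Void I is chaotic. The exponent
$\frac78\log(1/E)$ reflects the product $R\cdot R^{5/2}$ of the two
typical shears, taken over two crossings. Systematic cancellation of these
shears is prevented by the sign rule (\ref{sign}), which holds because
both twists increase with the action.

The description is nevertheless not exact, for any $\alpha$ and $L$. At a
residual set of small energies, the chaotic set coexists with infinitely
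many islands that crowd against the edge of Void I. These islands occur in
windows of energy of width about $1/km^3$, with $m$ large, which may
explain why they were not seen numerically. The sum of $(km^3)^{-d}$ over
admissible triples converges for $d>3/4$, so the dimension $3/4$ is the
best that this family of orbits can give.

We have not computed $c$ or $E_0$, and we have not shown that the chaotic
set is a single ergodic component. It also remains open whether, for most
small energies in the sense of Lebesgue measure, there are no islands at
all outside Void I.

\end{document}
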